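\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Nc}{\mathcal N}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for quasineutral Vlasov equations]{Plasma echo cascade and non-uniqueness of smooth solutions for quasineutral Vlasov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $C^\infty$ solutions of the Vlasov--Benney equation and of the kinetic isothermal and incompressible Euler equations are not determined by their initial data in any dimension $d\ge2$. We construct a positive Schwartz datum from which uncountably many Schwartz solutions start, without any external force. In two dimensions, such data accumulate at every equilibrium that has a stable direction but is not Penrose stable. They also accumulate at the classical two-stream equilibrium. The solutions separate through a cascade of plasma echoes that comes from infinite frequency at the initial time.
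\end{abstract}

\maketitle

\section{Introduction}

We consider the quasineutral Vlasov equations on $\T^d\times\R^d$, where $\T=\R/2\pi\Z$,
\begin{equation}\label{vlasov}
\begin{cases}
\partial_tf+v\cdot\nabla_xf-\nabla_x\phi\cdot\nabla_vf=0,\\
\int f\,dv=\Nc(\phi),\\
f|_{t=0}=f_0,
\end{cases}
\end{equation}
with one of the three laws
\[
\Nc(\phi)=1+\phi,\qquad
\Nc(\phi)=\frac{e^\phi}{(2\pi)^{-d}\int e^\phi\,dx},\qquad
\Nc(\phi)=1.
\]
These are the Vlasov--Benney equation, the kinetic isothermal Euler equation, and the kinetic incompressible Euler equation. They are the formal limits of Vlasov--Poisson systems as the Debye length tends to zero. The third one also describes Brenier's generalized incompressible flows \cite{Br}. We set $\kappa=1$ for the first two laws and $\kappa=0$ for the third.

Let $\Sc$ be the space of smooth functions of $(x,v)$ that decay rapidly in $v$ together with all derivatives. A \emph{smooth solution} consists of a nonnegative $f\in C^\infty([0,T];\Sc)$ and a potential $\phi\in C^\infty([0,T]\times\T^d)$. The force in \eqref{vlasov} costs one derivative of the unknown, so the usual estimate for the difference of two solutions does not close, however regular they are. This leads to a basic question:
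\begin{center}
{\it Is a smooth solution of \eqref{vlasov} determined by its initial datum?}
\end{center}
The known positive answers require analyticity or a stability condition. We show that in general the answer is negative.

An \emph{equilibrium} is a Schwartz function $\mu(v)\ge0$ with $\int\mu=1$. With $\hat\mu(\eta)=\int e^{-i\eta\cdot v}\mu\,dv$, its Penrose function is
\[
D_\mu(e,z)=\kappa+|e|^2\int_0^\infty e^{-z\sigma}\sigma\,\hat\mu(\sigma e)\,d\sigma,
\qquad e\in\R^d\setminus\{0\},\quad \Re z\ge0.
\]
The direction $\R e$ is \emph{stable} if $D_\mu(e,\cdot)$ has no zero, \emph{unstable} if it has a zero with $\Re z>0$, and \emph{marginal} if it has a zero with $\Re z=0$. We call $\mu$ \emph{Penrose stable} if every direction is stable.

\begin{theorem}[Non-uniqueness of smooth solutions]\label{main}
Let $d=2$, let $\Nc$ be any of the three laws, and let $\mu$ be an equilibrium with two distinct marginal directions. Then every neighborhood of $\mu$ in $\Sc$ contains a datum $f_0>0$ for which \eqref{vlasov} has uncountably many smooth solutions
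\[
f\in C^\infty([0,1];\Sc).
\]
One of them is the free flow $f_0(x-tv,v)$, with $\phi=0$.
\end{theorem}

The hypothesis holds for the two-stream equilibrium
\[
\hat\mu(\eta)=e^{-\theta|\eta|^2/2}\cos(\eta\cdot v_0),\qquad 0<|v_0|<1,
\]
at small temperature $\theta$. Indeed, $D_\mu(e,0)$ is real, equals $\kappa+1/\theta$ for $e\perp v_0$, and tends to $\kappa-|v_0|^{-2}<0$ as $\theta\to0$ for $e\parallel v_0$. Multiplying the solutions by a Maxwellian in $(v_3,\dots,v_d)$ gives non-uniqueness in every dimension $d\ge3$.

The second result shows that non-uniqueness begins as soon as stability is lost.

\begin{theorem}[Penrose dichotomy]\label{dichotomy}
Let $d=2$, and let $\mu$ be an equilibrium with at least one stable direction.
\begin{enumerate}
\item[\rm(i)] \emph{Non-uniqueness.} If $\mu$ is not Penrose stable, then the conclusion of Theorem~\ref{main} holds.
\item[\rm(ii)] \emph{Uniqueness.} If $\mu$ is Penrose stable and $\kappa=1$, then $\mu$ has a neighborhood in $\Sc$ such that two smooth solutions with the same datum in this neighborhood agree for small times.
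\end{enumerate}
\end{theorem}

Part (ii) is essentially due to Han-Kwan and Rousset \cite{HKR}. Their stability condition is formulated differently, so we recall the short argument in the Appendix. We do not treat $d=1$, or equilibria that are unstable in every direction and have fewer than two marginal directions.

\subsection{Comparison with Previous Results}\leavevmode

\medskip
\noindent\textbf{Well-posedness.}
Local solutions exist in analytic classes; see Grenier \cite{Gr} and Jabin and Nouri \cite{JN}. For the Vlasov--Benney equation in Sobolev spaces, Bardos and Besse \cite{BB} proved well-posedness for one-bump profiles in one dimension. Han-Kwan and Rousset \cite{HKR} proved it in all dimensions under a pointwise Penrose condition.

\medskip
\noindent\textbf{Ill-posedness.}
Near unstable equilibria, Bardos and Nouri \cite{BN}, Han-Kwan and Nguyen \cite{HKN}, and Baradat \cite{Ba} proved ill-posedness in the sense of Hadamard. In particular, a solution map cannot be H\"older continuous from $H^s$ to $L^2$. These are the closest earlier results. They compare solutions with different data and leave uniqueness open. The Cauchy--Riemann equations, for instance, have the same kind of instability and yet have unique solutions.

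\medskip
\noindent\textbf{Non-uniqueness.}
For kinetic models, non-uniqueness was recently obtained for the forced one-dimensional Vlasov--Poisson equation by Iacobelli \cite{Ia}, and for weak solutions of the Vlasov--Navier--Stokes system by Li \cite{Li}. Smooth non-uniqueness is classical for specially constructed linear operators, through the examples of Pli\'s and Cohen; see \cite{Ho,AB}. M\'etivier \cite{Me} constructed analytic nonlinear systems with this property. In Theorem~\ref{main} the equation is given, and only the datum can be chosen. To our knowledge, it is the first example of non-unique smooth solutions of \eqref{vlasov}.

\subsection{Overview of the Construction}

We prescribe the potentials and look for one datum compatible with all of them. This is a linear problem for $f_0$. Each potential is a sum of short pulses, whose frequencies tend to infinity as $t\to0^+$. Each generation of pulses produces the next one, of lower frequency. Inverse cascades of this type were used for the Navier--Stokes equations by Cheskidov, Dai, and Palasek \cite{CDP}. Trigonometric fields with changing directions and disjoint activation intervals were used for advection--diffusion by Cheskidov and Liu \cite{CL}. Those cascades rely on diffusion and are singular at the initial time.

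A pulse in a marginal direction almost solves the linearized equation. A small change of the datum, which has zero density under the free flow, makes the pulse grow and then decay by a factor larger than any power of its frequency. Such a change of sign of the growth rate also underlies \cite{Ho,AB}. This gives the principal part.

The remaining error is removed by plasma echoes \cite{GOM}; see \cite{Be,Lu} for echo chains at large times. We store the error in the datum as a highly oscillatory corrector with zero density. An earlier pulse of higher frequency demodulates it, and the resulting density cancels the error. Since a pulse acts only on resonant particles, we must show that every density can be carried by particles whose initial velocities lie on two lines. The new error is quadratic in the pulse, and a Nash--Moser type iteration converges in $C^\infty$.

\section{Settings}

From now on $d=2$. We write $\jp v=(1+|v|^2)^{1/2}$, and $e^\perp$ is the rotation of $e$ by $\pi/2$. The \emph{spectrum} of $g\in\Sc$ is the support of its Fourier transform $\hat g(k,\eta)$ in $(x,v)$.

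We denote by $R_\phi g(t,x)$ the density $\int f\,dv$ of the solution of the first equation in \eqref{vlasov} with given potential $\phi$ and datum $g$. The Fourier coefficients of $R_0g(t)$ are $\hat g(k,tk)$. Hence
\begin{equation}\label{invisible}
R_0g(t)=0\qquad\text{if }\ \eta-tk\ne0\ \text{ on the spectrum of }g.
\end{equation}

\subsection{Adjusting the equilibrium}

\begin{lemma}\label{adjust}
Let $E$ consist of one or two non-parallel unit vectors, and let $\mu$ be an equilibrium with $D_\mu(e,0)=0$ for $e\in E$. Let $s>0$ be small, and let $|\tilde e-e|+|z_e|\le s$ and $\Re z_e\ge0$ for $e\in E$. Then there is a positive equilibrium $\tilde\mu=\mu+O(s)$ in $\Sc$ with $D_{\tilde\mu}(\tilde e,z_e)=0$ for $e\in E$.
\end{lemma}

\begin{proof}
The expression $D_\nu-\kappa$ is linear in $\nu$. Let $\{e,e'\}\supset E$ be a basis of unit vectors. Take real $\theta,\omega\in C_c^\infty(\R)$ with $\int\theta=0$ and $\int\omega=|\det(e,e')|$, and put
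\[
\nu(v)=\epsilon\,\theta(e\cdot v/\epsilon)\,\omega(e'\cdot v).
\]
Then $\int\nu=0$, $D_\nu(e',0)-\kappa=0$, and $D_\nu(e,0)-\kappa=\int_0^\infty\sigma\hat\theta\,d\sigma$. The last number is independent of $\epsilon$ and can be any complex number.

Let $M_0$ be the standard Maxwellian. For any $\epsilon'>0$ we thus obtain finitely many $\nu_j$ of zero mass, with $\sum|\nu_j|\le\epsilon'M_0$, such that the vectors $(D_{\nu_j}(e,0)-\kappa)_{e\in E}$ form the standard real basis of $\mathbb C^E$. Put $\tilde\mu=(1-s)\mu+sM_0+\sum c_j\nu_j$. For small $s$, the conditions $D_{\tilde\mu}(\tilde e,z_e)=0$ form a linear system for $(c_j)$ with matrix close to the identity. Its solution satisfies $|c_j|\le Cs$, with $C$ independent of $\epsilon'$. Hence $\tilde\mu>0$ if $C\epsilon'<1$.
\end{proof}

The Galilean symmetry $f\mapsto f(t,x+tv_0,v+v_0)$ replaces $D_\mu(e,z)$ by $D_\mu(e,z-ie\cdot v_0)$. In Theorem~\ref{main} we may therefore move both marginal zeros to $z=0$. By Lemma~\ref{adjust}, it suffices to prove the theorem for a positive equilibrium $\bar\mu$ such that
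\[
D_{\bar\mu}(e,0)=0\qquad\text{for }e\in E=\{e_1,e_2\}\subset\Z^2,
\]
where $e_1,e_2$ are neither parallel nor orthogonal.

To obtain a positive datum we will need to enlarge the tail of $\bar\mu$. Fix a smooth radial $\mu_0\ge0$ of mass one, supported in $\frac14\le|v|\le2$ and positive on $\frac12\le|v|\le1$. Let $\mathcal M$ be the set of Schwartz functions
\begin{equation}\label{class}
\mu=\bar\mu+\sum_{j\ge1}\epsilon_j\bigl(4^{-j}\mu_0(2^{-j}v)-\mu_0(v)\bigr),\qquad 0\le\epsilon_j\le4^{-j}.
\end{equation}
For radial $\nu$, Fourier inversion gives $D_\nu(e,0)-\kappa=2\pi\nu(0)$. Hence every $\mu\in\mathcal M$ satisfies
\begin{equation}\label{mu}
\int\mu=1,\qquad D_\mu(e,0)=0\quad(e\in E),\qquad
|\partial^\alpha\mu|\le C_\alpha\jp v^{-3-|\alpha|}.
\end{equation}
We carry out the construction for an arbitrary $\mu\in\mathcal M$ and choose it at the end.

\subsection{Choice of parameters}

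Let
\[
\lambda_n=\bigl\lceil\exp\bigl((6/5)^n\bigr)\bigr\rceil,\qquad \delta_n=2^{-4n^2}.
\]
The construction has stages $n\ge n_0$, where $n_0$ is large, and we put $\varepsilon=\lambda_{n_0}^{-1}$. At stage $n$ we abbreviate
\begin{gather*}
\lambda=\lambda_n,\qquad \Lambda=\lambda_n^{11/10},\qquad l=\lambda_{n+1}\sim\lambda^{6/5},\\
\delta=\delta_n,\qquad h=\delta_{n+1},\qquad P=2^n,\qquad t_*=24Ph=\tfrac32\delta P^{-7}.
\end{gather*}
All constants are independent of $n$, $n_0$, $\mu\in\mathcal M$, and the exponents $N$ introduced in Section~\ref{sec-corrector}. A function is \emph{negligible} if it is bounded by $C_M\lambda^{-M}$ for every $M$. Every fixed power of $P/h$ is $\lambda^{o(1)}$, while $e^{-cP}$ is negligible for every $c>0$.

\subsection{Building Blocks}

The \emph{windows} of stage $n$ are the $4P$ intervals
\[
I=[t_I,t_I+h],\qquad t_I\in\{2h,5h,\dots,(12P-1)h\}.
\]
They lie in $[2h,t_*/2]$, at distance at least $2h$ from one another. Divide them into $P$ \emph{groups} of four consecutive windows. In each group, the first two windows have direction $e_1$ and the last two have direction $e_2$. For a direction $e$ we use the variables
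\[
y=e^\perp\cdot x,\qquad w=e\cdot v,\qquad u=e^\perp\cdot v,\qquad a=u/|e|^2,
\]
so that $dv=dw\,da$. The other element of $E$ is denoted by $e'$.

Fix $\alpha_0,\beta_0\in C_c^\infty((0,1);[0,1])$, with $\alpha_0=1$ on $[\frac14,\frac34]$ and $\beta_0=1$ near the support of $\alpha_0$. For a window $I$ with direction $e$, put $\bar t=(t-t_I)/h$ and
\[
q_I(t,y)=\alpha_0(\bar t\,)\cos^2\frac{y-300\bar t^{\,2}}2,\qquad A_I=q_I^P,\qquad \beta_I(t)=\beta_0(\bar t\,).
\]
The \emph{pulse} of $I$ is
\[
\varphi_I=A_I(t,y)\cos(le\cdot x).
\]
It has zero mean in $x$. The envelope $A_I$ is a trigonometric polynomial of degree $P$ in $y$, and
\begin{equation}\label{envelope}
|\partial^\gamma_{t,y}A_I|\le C_\gamma(P/h)^{|\gamma|}q_I^{(P-|\gamma|)_+}.
\end{equation}
In the variables of the free flow, the first-order effect of the pulse on a datum $g$ is
\[
K^I_tg=\int_0^t(\nabla_v-s\nabla_x)\cdot\bigl[\nabla\varphi_I(s,x+sv)\,g\bigr]\,ds.
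\]
Note that $\nabla_v-s\nabla_x$ annihilates functions of $x+sv$.

A potential is \emph{admissible at stage $n$} if
\[
\phi=\sum_{n_0\le m<n}b_m\Phi_m,\qquad 0<b_m\le\lambda_m^{-30},
\]
where $\Phi_m$ is the sum of the four pulses of one group of stage $m$. Such a potential vanishes for $t\le\delta$, and
\begin{equation}\label{admissible}
|\partial_{t,x}^\alpha\phi|\le C_\alpha\,\varepsilon\,t^{20}\lambda^{(|\alpha|-22)_+}.
\end{equation}

\section{Basic Properties}

In this section $\phi$ is admissible at stage $n$. We decompose a solution into beams of equal initial velocity, as in \cite{Gr,HKR}. The bounds are uniform in $v$ because time derivatives commute with free transport and vanish initially; compare \cite{Kr}. Let $Z^j$ be any product of $j$ of the vector fields $\partial_t$, $\partial_{x_i}$, $\partial_{v_i}$, $v\cdot\nabla_v$.

\begin{lemma}\label{beams}
For $0\le t\le2$,
\begin{equation}\label{density}
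R_\phi g(t,x)=\int g\bigl(x-tv+Y_v(t,x),v\bigr)J_v(t,x)\,dv,
\end{equation}
where $J_v=\det(\mathrm{Id}+\nabla_xY_v)$, $Y_v=0$ for $t\le\delta$, and
\[
|Z^jY|+|Z^j(J-1)|\le C_j\,\varepsilon\,t^{20}\lambda^{(j-20)_+}.
\]
\end{lemma}

\begin{proof}
Consider the particles with initial velocity $v$. Since $|\nabla^2\phi|\le C\varepsilon$, the map from their initial position to their position at time $t$ is a diffeomorphism. Writing its inverse as $x-tv+Y_v$ gives \eqref{density}. Their velocity field $v+W_v(t,x)$ satisfies $|W|+|\nabla_xW|\le C\varepsilon$. With $\mathcal T=\partial_t+v\cdot\nabla_x$,
\[
(\mathcal T+W\cdot\nabla_x)W=-\nabla\phi,\qquad(\mathcal T+W\cdot\nabla_x)Y=-W,
\]
and $W=Y=0$ for $t\le\delta$.

The fields $Z$ commute with $\nabla_x$. Their only nonzero commutators with $\mathcal T$ are
\[
[\mathcal T,\partial_{v_i}]=-\partial_{x_i},\qquad[\mathcal T,v\cdot\nabla_v]=\partial_t-\mathcal T.
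\]
For fixed $v$, let $\omega_j(t)$ be the maximum of $\|Z^iW(t)\|_{L^\infty_x}$ over $i\le j$. Using the equation to eliminate $\mathcal TW$, we get
\[
|(\mathcal T+W\cdot\nabla_x)Z^jW|\le C_j\Bigl(\varepsilon t^{20}\lambda^{(j-21)_+}+\omega_j+\sum_{i=1}^j\omega_i\,\omega_{j+1-i}\Bigr).
\]
For $j=1$ the quadratic term contains the bounded factor $\nabla_xW$. Induction and Gr\"onwall's inequality give $\omega_j\le C_j\varepsilon t^{20}\lambda^{(j-21)_+}$. The same argument gives this bound for $Z^jY$, and $J$ costs one more derivative.
\end{proof}

We call $V(x,v)$ \emph{slow} if $|\partial^\alpha_{x,v}V|\le C_\alpha\lambda^{C}\Lambda^{|\alpha|}\jp v^{-3}$, with the exponent $C$ independent of $\alpha$.

\begin{lemma}[Phase mixing]\label{mixing}
Fix $c>0$, and let $n_0$ be large. Let $V$ be slow and $t\in[0,1]$. Suppose that $|\eta-tk|\ge clh$, and also that $|\eta-tk|\ge ct|k|$ if $t\ge\delta$. Then $R_\phi[Ve^{i(k\cdot x+\eta\cdot v)}](t)$ is negligible.
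\end{lemma}

\begin{proof}
Let $\Omega=|\eta-tk|$. The phase in \eqref{density} is $k\cdot x+(\eta-tk)\cdot v+k\cdot Y_v$. By Lemma~\ref{beams}, $|k||\nabla_v^jY|\le C_j\varepsilon\Omega\lambda^{j-1}$ for $j\ge1$. Thus its $v$-gradient has length at least $\Omega/2$, and each integration by parts gains a factor $\Lambda/\Omega\le C\lambda^{-1/20}$.
\end{proof}

\section{Estimate for the Principal Part}

We now modify $\mu$ so that every pulse solves the linearized equation to infinite order.

\begin{proposition}\label{principal}
There are real $B_n\in\Sc$ with $R_0B_n=0$, each seminorm of which is $O(\lambda_n^{-1/2})$, with the following property. Let $B=\sum_{n\ge n_0}B_n$. Then, for every window $I$ of every stage $n\ge n_0$,
\[
R_0\bigl[K_t^I(\mu+B)\bigr](t)-\kappa\varphi_I(t)\quad\text{is negligible for }0\le t\le1.
\]
\end{proposition}

\begin{proof}
Fix a window $I$ with direction $e$, and write $A=A_I$.

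\textbf{Expansion of the response.}
For real $g$, an integration by parts in $v$ gives
\[
R_0[K^I_tg](t)=\operatorname{div}_x\int_0^t(t-s)\int\nabla\varphi_I\bigl(s,x-(t-s)v\bigr)\,g(x-tv,v)\,dv\,ds.
\]
After the substitution $\sigma=l(t-s)$, this equals $\Re(e^{ile\cdot x}L[g])$, where
\[
L[g]=\Bigl(ie+\frac{\nabla_x}l\Bigr)\cdot\int_0^\infty\!\!\int\sigma e^{-i\sigma w}
\Bigl(iAe+\frac{\partial_yA}le^\perp\Bigr)\Bigl(t-\frac\sigma l,y-\frac{\sigma u}l\Bigr)g(x-tv,v)\,dv\,d\sigma.
\]
Suppose that $g$ belongs to $\mathcal M$ or to a bounded subset of $\Sc$. Integration by parts in $w$, together with \eqref{mu}, gives
\[
\Bigl|\int e^{-i\sigma w}\partial_x^\beta g(x-tv,v)\,dw\Bigr|\le C_{\beta,M}\jp u^{-2}(1+\sigma\jp u)^{-M}.
\]
Taylor's formula for $A$ and \eqref{envelope} therefore yield, for every $M$,
\begin{equation}\label{expansion}
L[g]=\sum_{j<M}l^{-j}\sum_{|\gamma|\le j}d_{j\gamma}[g](t,x)\,\partial_{t,y}^\gamma A+O\bigl((P/lh)^M\bigr).
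\end{equation}
Each $d_{j\gamma}[g]$ is a fixed linear combination of $x$-derivatives of the integrals
\begin{equation}\label{moments}
\int_0^\infty\sigma^{p}\int e^{-i\sigma w}u^{p'}g(x-tv,v)\,dv\,d\sigma,\qquad p>p'\ge0.
\end{equation}
The leading coefficient $d_{00}[g]$ is $-|e|^2$ times the integral with $(p,p')=(1,0)$. In particular $d_{00}[\mu]=\kappa$ by \eqref{mu}, and the $d_{j\gamma}[\mu]$ are uniformly bounded constants. All the integrals \eqref{moments} vanish at time $t$ if $\eta-tk\notin\R e$ on the spectrum of $g$.

\textbf{Backgrounds with zero density.}
Let $\varsigma(t,y)=\sum_{p\ne0}\hat\varsigma(t,p)e^{ipy}$ be a smooth complex function supported in $t\in I$. Fix a large constant $C_1$ and $\omega\in C_c^\infty((C_1,2C_1))$ with $\int\sigma\omega\,d\sigma=-1/4\pi^2$. Define
\[
B[\varsigma]=2\Re\sum_{p\ne0}\iint\hat\varsigma(s,p)\,\frac1{|p|}\omega\Bigl(\frac\sigma{|p|}\Bigr)e^{i(\sigma w+p(y+su))}\,d\sigma\,ds.
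\]
Each seminorm of $B[\varsigma]$ is bounded by some $C^m$ norm of $\varsigma$. On its spectrum,
\[
\eta-tk=\pm\bigl(\sigma e+p(s-t)e^\perp\bigr),\qquad\sigma\ge C_1|p|,\quad s\in I.
\]
This vector never vanishes, so $R_0B[\varsigma]=0$. It is not parallel to $e$ unless $t\in I$. If $C_1$ is large, it is not parallel to $e'$ for any $t\in[0,1]$. Hence $B[\varsigma]$ does not contribute to the sum in \eqref{expansion} for any other window, of any stage.

For the window $I$, only the plus sign contributes to \eqref{moments}, and Fourier inversion gives $d_{00}[B[\varsigma]]=\varsigma$. The other coefficients are obtained from time derivatives of $\varsigma$ by Fourier multipliers in $y$ of polynomial growth.

\textbf{Solving order by order.}
Insert $g=\mu+\sum_{j\ge1}l^{-j}B[\varsigma_j]$ into \eqref{expansion}. The term of order zero is $\kappa A$. The coefficient of $l^{-j}$ is $\varsigma_jA+\mathcal E_j$. Here $\mathcal E_j$ is a combination of the $\partial^\gamma A$, $|\gamma|\le j$, whose coefficients are functions of $(t,y)$ determined by $\mu,\varsigma_1,\dots,\varsigma_{j-1}$.

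Let $\vartheta$ be smooth, with $\vartheta=0$ on $[0,\frac14]$ and $\vartheta=1$ on $[\frac12,1]$. Let $\varpi$ be a smooth periodic function of mean one, supported where $\cos^2(\cdot/2)\le\frac12$. Define inductively
\[
\varsigma_j=-\vartheta(q_I)\frac{\mathcal E_j}{A}+c_j(t)\,\varpi(y-300\bar t^{\,2}),
\]
where $c_j(t)$ makes the mean in $y$ vanish. The quotient $\partial^\gamma A/A$ is a polynomial in $P$, $1/q_I$, and derivatives of $q_I$. Hence $\|\varsigma_j\|_{C^m}\le C(P/h)^{C}$ with $C=C(j,m)$. Moreover, $\varsigma_jA+\mathcal E_j$ is supported where $q_I\le\frac12$, so it is negligible for each fixed $j$ by \eqref{envelope}.

Choose $j_n\to\infty$ so slowly that $\|\varsigma_j\|_{C^{j_n}}\le l^{1/2}$ for $1\le j\le j_n$, for all windows of stage $n$ and all $\mu\in\mathcal M$. Let $B_n$ be the sum of $\sum_{j\le j_n}l^{-j}B[\varsigma_j]$ over these $4P$ windows. Each seminorm of $B_n$ is $O(Pl^{-1/2})=O(\lambda^{-1/2})$, so \eqref{expansion} applies to $\mu+B$. Fix $M$ and let $n$ be large. The terms of total order $1,\dots,M-1$ in $1/l$ are negligible, and those of higher order sum to $O(l^{1-M})$. Since $M$ is arbitrary, $L[\mu+B]-\kappa A$ is negligible.
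\end{proof}

\section{Construction of Corrector}\label{sec-corrector}

\subsection{Densities carried by two lines}

Choose real even functions $\chi_e\in C^\infty(\R^2)$, $e\in E$, which vanish for $|k|\le\frac14$. For $|k|\ge\frac12$ we require that they be homogeneous of degree zero, with $\sum_e\chi_e^2=1$. Since $e_1,e_2$ are neither parallel nor orthogonal, we can arrange that
\[
|k\cdot e|\ge c|k|,\qquad|k\cdot e^\perp|\ge c|k|\qquad\text{on }\operatorname{supp}\chi_e.
\]

Let $\phi$ be admissible at stage $n$. Multiply $Y$ by a fixed cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$, and redefine $J$ accordingly. Write $X=(t,x)$ and $\xi=(\tau,k)$, and normalize the Fourier transform by $c=\sum_k\int\hat c(\xi)e^{i\xi\cdot X}d\tau$. Put
\[
v_\xi=-\frac{\tau\,e^\perp}{k\cdot e^\perp},\qquad S(X,\xi)=k\cdot Y_{v_\xi}(X),
\]
and define, for functions on $\R\times\T^2$,
\[
F_ec(X)=\sum_k\int e^{i\xi\cdot X+iS(X,\xi)}J_{v_\xi}(X)\,\chi_e(k)\,\hat c(\xi)\,d\tau.
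\]
By \eqref{density}, on $[0,1]$ this is the density of a datum carried by the line $e\cdot v=0$. It has zero mean in $x$, by the change of variables $x\mapsto x+Y$. It equals $\chi_e(D_x)c$ for $t\notin[\delta,2]$.

\begin{proposition}\label{lines}
Let $r$ be a real function on $[0,1]\times\T^2$ with zero mean in $x$, vanishing for $t\le\delta$, and with $\|r\|_{C^m}\le C_m\lambda^m$ for all $m$. Then there are real functions $c_e$, supported in $\delta/4\le t\le4$, such that
\[
\sum_{e\in E}F_ec_e=-r\ \text{ on }[0,1],\qquad
\|c_e\|_{L^2}\le C\|r\|_{L^\infty},\qquad\|c_e\|_{H^m}\le C_m'\lambda^{m+C}.
\]
The exponent $C$ does not depend on $m$.
\end{proposition}

\begin{proof}
On functions of $v_\xi$, the operators $|k|\partial_k$ and $|\xi|\partial_\tau$ act as combinations of $\partial_v$ and $v\cdot\nabla_v$ with coefficients of order zero. Lemma~\ref{beams} thus gives
\begin{equation}\label{symbol}
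|\partial_X^\alpha\partial_k^\beta\partial_\tau^jS|\le C\varepsilon t^{20}|k|^{1-|\beta|}|\xi|^{-j}\lambda^{(|\alpha|+|\beta|+j-20)_+},
\end{equation}
and the same bound for $|k|(J_{v_\xi}-1)$. We also have the crude estimate
\begin{equation}\label{crude}
\|F_ec\|_{H^m}+\|F_e^*c\|_{H^m}\le C_m\sum_{j\le m+2}\lambda^{m+2-j}\|c\|_{H^j}.
\end{equation}
Indeed, only a bounded time interval has to be considered. For $F_e$ we differentiate under the integral. For $\widehat{F_e^*c}$ we integrate by parts $m+2$ times in $X$, using $|\xi+\nabla_XS|\ge|\xi|/2$.

\textbf{The normal operator.}
We use Kuranishi's change of variables; compare \cite{AF}. Extend $S$ to all $\xi\in\R^3$ by a conic cutoff in $k$ that equals one on $\operatorname{supp}\chi_e$ and vanishes near $k=0$. Regard functions on $\R\times\T^2$ as periodic functions on $\R^3$. By Poisson summation, $F_eF_e^*\varrho(X)$ is the oscillatory integral
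\[
\frac1{(2\pi)^3}\iint e^{i(X-X')\cdot\omega}\chi_e(k)^2J_{v_\xi}(X)J_{v_\xi}(X')\varrho(X')\,dX'\,d\xi,
\]
where
\[
\omega=\xi+\int_0^1\nabla_XS\bigl(X'+s(X-X'),\xi\bigr)\,ds.
\]
By \eqref{symbol}, $|\partial_\xi\omega-\mathrm{Id}|\le C\varepsilon$ and $|\omega-\xi|\le C\varepsilon|k|$. We may therefore take $\omega=(\omega_t,\omega_x)$ as the variable of integration. This gives $F_eF_e^*=\chi_e(D_x)^2+\mathcal A_e$, where $\mathcal A_e$ has the amplitude
\[
p(X,X',\omega)=\chi_e(k)^2J_{v_\xi}(X)J_{v_\xi}(X')\det\frac{\partial\xi}{\partial\omega}-\chi_e(\omega_x)^2.
\]
The factor $|k|$ in the $(X,X')$-derivatives of $\xi$ is compensated, since each $\xi$-derivative in \eqref{symbol} gains $1/|k|$. The chain rule then gives
\[
|\partial^\gamma_{X,X',\omega}\,p|\le C_\gamma\varepsilon\lambda^{(|\gamma|-18)_+}.
\]
Also, $p=0$ if $t,t'$ are both negative or both larger than $2$.

The symbol $\mathfrak a(X,\xi)=e^{-i\xi\cdot X}\mathcal A_e(e^{i\xi\cdot X})$ equals
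\[
(2\pi)^{-3}\iint e^{-iX''\cdot\omega}p(X,X+X'',\xi+\omega)\,dX''d\omega.
\]
Integrating by parts four times in $X''$ and six times in $\omega$, we obtain $|\partial_X^\alpha\mathfrak a|\le C_\alpha\varepsilon\jp t^{-2}\lambda^{(|\alpha|-8)_+}$. Expanding $\mathfrak a$ in Fourier modes of $X$ writes $\mathcal A_e$ as an integrable superposition of modulated Fourier multipliers. The iterated commutator $\operatorname{ad}_\partial^\alpha\mathcal A_e$ has symbol $\partial_X^\alpha\mathfrak a$. Hence
\begin{equation}\label{normal}
\|\operatorname{ad}_\partial^\alpha\mathcal A_e\|_{L^2\to L^2}\le C_\alpha\varepsilon\lambda^{|\alpha|}.
\end{equation}
In particular, $F_e$ is bounded on $L^2$.

\textbf{Localization in time.}
Take $\zeta\in C_c^\infty((\delta/4,4))$ with $\zeta=1$ on $[\delta/2,3]$ and $|\zeta^{(j)}|\le C_j\delta^{-j}$. Let
\[
T_e=\bigl(F_e-\chi_e(D_x)\bigr)(1-\zeta).
\]
On the support of its kernel, $t\in[\delta,2]$ and $|t-t'|\ge t/2$. There the kernel is
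\[
\frac{1-\zeta(t')}{(2\pi)^3}\sum_k\chi_e(k)\int e^{i\xi\cdot(X-X')+iS(X,\xi)}J_{v_\xi}(X)\,d\tau,
\]
and the $\tau$-derivative of the phase has modulus at least $|t-t'|/2$. Apply $\partial_{X'}^\alpha$ to the integral and integrate by parts $j=|\alpha|+4$ times in $\tau$. Every resulting term contains a derivative of $J$, or a derivative of $S$ of order at least two. By \eqref{symbol}, the integrand is bounded by
\[
C_\alpha\varepsilon t^{19}|t-t'|^{-j}|\xi|^{-4}\lambda^{|\alpha|}.
\]
Taking Hilbert--Schmidt norms and using $\delta^{-m}\le C_m\lambda$, we conclude that
\begin{equation}\label{offdiag}
\|T_e^*\|_{L^2\to L^2}\le C\varepsilon,\qquad\|T_e^*\|_{L^2\to H^m}\le C_m\lambda^{m+1}.
\end{equation}

\textbf{Inversion.}
Extend $r$ by zero to $t<0$, and beyond $t=1$ by Seeley's extension operator, with support in $t\le2$. This preserves the hypotheses and the size of $\|r\|_{L^\infty}$, up to constants. By \eqref{normal} and \eqref{offdiag}, a Neumann series solves
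\begin{equation}\label{neumann}
\varrho+\sum_e\mathcal A_e\varrho-\sum_eF_eT_e^*\varrho=-r
\end{equation}
among real $L^2$ functions with zero mean in $x$. Put
\[
c_e=F_e^*\varrho-T_e^*\varrho=\chi_e(D_x)\varrho+\zeta\bigl(F_e-\chi_e(D_x)\bigr)^*\varrho.
\]
Then $\sum F_ec_e=-r$, and the $L^2$ bound holds. For $t\notin[\delta/4,4]$ this identity reads $\varrho=0$, so $c_e=0$ there.

Finally, $\|F_eT_e^*\varrho\|_{H^m}\le C_m\lambda^{m+3}$ by \eqref{crude} and \eqref{offdiag}. Commuting derivatives through $\mathrm{Id}+\sum\mathcal A_e$ in \eqref{neumann} and using \eqref{normal}, we get $\|\varrho\|_{H^m}\le C_m\lambda^{m+3}$ by induction on $m$. The bound for $c_e$ follows from \eqref{crude} and \eqref{offdiag}.
\end{proof}

\subsection{The echo}\label{sec-echo}

Let $N\ge N_*$, where $N_*\ge100$ is a large constant, and put
\[
b=\lambda^{-2N/3}.
\]
Suppose we are given an admissible $\phi$, a group of stage $n$, and a function $r$ as in Proposition~\ref{lines} with $\|r\|_{L^\infty}\le\lambda^{-N}$. For each $e\in E$ we define a corrector $g_e$.

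Take $\zeta_1\in C_c^\infty((\delta/8,5))$, equal to one on $[\delta/4,4]$, with $|\zeta_1^{(j)}|\le C_j\delta^{-j}$. Let $\tilde c_e=\zeta_1\Pi c_e$, where $\Pi$ is the Fourier projection onto $|\xi|\le\Lambda$. By Proposition~\ref{lines}, $\|c_e-\tilde c_e\|_{H^2}$ is negligible. Since $\|F_ec\|_{L^\infty}\le C\|c\|_{H^2}$,
\begin{equation}\label{cancel}
r+\sum_eF_e\tilde c_e\quad\text{is negligible on }[0,1].
\end{equation}
Fix a real Schwartz function $\psi$ with $\psi(0)=1$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Define the real function
\[
U(x,v)=\psi(w)\sum_k\frac{|k\cdot e^\perp|}{i\,k\cdot e}\,\chi_e(k)\,\widehat{\tilde c_e}(-a\,k\cdot e^\perp,k)\,e^{ik\cdot x}.
\]
With $\tau=-a\,k\cdot e^\perp$ we have $|\tau|\ge|a|$ and $k\cdot v=-\tau+O(\Lambda|w|)$. Also $|\partial_\tau^j\widehat{\tilde c_e}|\le C_{j,M}\lambda^{-N}\jp{\tau/\Lambda}^{-M}$. Therefore
\begin{equation}\label{Ubound}
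|\partial_{x,v}^\alpha(v\cdot\nabla_x)^jU|\le C_{\alpha,j,M}\lambda^{-N}\Lambda^{2+|\alpha|+j}\jp w^{-M}\jp{a/\Lambda}^{-M}.
\end{equation}
Let $\boldsymbol\delta$ denote the Dirac mass. The substitution $a\mapsto\tau$ in \eqref{density} gives
\begin{equation}\label{linedensity}
R_\phi\bigl[(e\cdot\nabla_xU)\,\boldsymbol\delta(w)\bigr]=F_e\tilde c_e\qquad\text{on }[0,1].
\end{equation}

Let $I_1<I_2$ be the two windows of the group with direction $e$. Put
\[
m_j=\int A_{I_j}(s,y+su)\,ds,\qquad m_j'=\int sA_{I_j}(s,y+su)\,ds,\qquad\Delta=m_1m_2'-m_2m_1'.
\]
We claim that $chP^{-1/2}\le m_j\le h$ for all $(y,u)$. Along the line $y+su$, the angle in the definition of $q_I$ is a polynomial in $\bar t$ with second derivative $-600$. On one of the intervals $[\frac14,\frac38]$ and $[\frac58,\frac34]$, its derivative has modulus at least $75$ and varies by a factor at most two. The angle covers a full period there, and the claim follows from $\int_0^{2\pi}\cos^{2P}(\theta/2)\,d\theta\ge cP^{-1/2}$.

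Since $2h\le s_2-s_1\le4h$ for $s_j\in I_j$, we get $ch^3/P\le\Delta\le4h^3$. Thus
\begin{equation}\label{Xi}
\Xi:=\frac1{4h^3}\sum_{0\le j<P^2}\Bigl(1-\frac\Delta{4h^3}\Bigr)^j\qquad\text{satisfies}\qquad|1-\Delta\Xi|\le e^{-cP}.
\end{equation}
The functions $m_j\Xi$ have frequencies $|k|\le CP^3$ and $|\eta|\le CP^3t_*$. By Bernstein's inequality, each of their derivatives costs at most $CP^3$. The corrector is
\[
g_e=\frac{U\,\Xi}{\pi b}\bigl(m_1\Theta_{I_2}-m_2\Theta_{I_1}\bigr),\qquad
\Theta_I=\int\beta_I(s)\sin\bigl(le\cdot(x+sv)\bigr)\,ds.
\]
By \eqref{Ubound} its size is $\lambda^{C-N/3}$, and each derivative, including $v\cdot\nabla_x$, costs at most $l$. Hence, for $N_*$ large,
\begin{equation}\label{gbound}
|\partial_{x,v}^\alpha(v\cdot\nabla_x)^jg_e|\le C_{\alpha,j,M}\,P^{-1}\,l^{|\alpha|+j+M-N/4}\jp v^{-M}.
\end{equation}

\begin{lemma}\label{gap}
On the spectrum of $g_e$,
\begin{alignat*}{2}
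|e^\perp\cdot(\eta-tk)|&\ge\delta/16&\qquad&\text{for }0\le t\le t_*,\\
|(e')^\perp\cdot(\eta-tk)|&\ge1&&\text{for }t\in[0,h]\cup[t_*,1].
\end{alignat*}
In particular, $R_0g_e=0$ on $[0,1]$.
\end{lemma}

\begin{proof}
The factor $U$ contributes $(t'-t)\,k\cdot e^\perp$ to the first quantity, where $t'\ge\delta/8$ and $k\cdot e^\perp$ is a nonzero integer. The factor $m_j\Xi$ contributes $O(P^3t_*)=O(\delta P^{-4})$, and $\Theta_I$ contributes nothing. To the second quantity, $\Theta_I$ contributes $\pm l(s-t)\,e\cdot(e')^\perp$ with $|s-t|\ge h$, while the other factors contribute $O(\Lambda)$. The last assertion follows from \eqref{invisible}.
\end{proof}

\begin{lemma}[Echo]\label{echo}
For $t_*\le t\le1$, the function
\[
R_\phi\bigl[b(K_t^{I_1}+K_t^{I_2})g_e\bigr](t)-F_e\tilde c_e(t)
\]
is negligible.
\end{lemma}

\begin{proof}
Let $V$ be slow and $\theta_s=le\cdot(x+sv)$. For windows $I,I'$ with direction $e$, the function $K_t^I(V\Theta_{I'})$ is a superposition of slow functions times $e^{\pm i\theta_s\pm i\theta_{s'}}$, where $s\in I$ and $s'\in I'$. For equal signs, $|\eta-tk|\ge lt$, because $s,s'\le t/2$. For opposite signs and $I\ne I'$, we have $k=0$ and $|\eta|\ge2lh$. These terms have negligible density by Lemma~\ref{mixing}.

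For $I=I'$ the terms with opposite signs add up to
\[
\frac12\int(\nabla_v-s\nabla_x)\cdot\Bigl[V\bigl(-lA_I\,e\,\Re\Gamma_s+\partial_yA_I\,e^\perp\Im\Gamma_s\bigr)\Bigr]ds,
\]
where $A_I$ is evaluated at $(s,y+su)$ and
\[
\Gamma_s(w)=\int\beta_I(s')e^{il(s'-s)w}\,ds'.
\]
Since $\beta_I=1$ near every relevant $s$, we have
\[
\int\Gamma_s\,dw=\frac{2\pi}l,\qquad\int w^j\Gamma_s\,dw=0\quad(j\ge1),\qquad|\Gamma_s|+|\Gamma_s'|\le C_Ml\jp{lhw}^{-M}.
\]
For any slow $\tilde V$, the $j$-th derivative of $w\mapsto\int\tilde V(x-tv+Y_v,v)J_v\,da$ is bounded by $C_j\lambda^C\Lambda^j$. Since $\Lambda/lh\le C\lambda^{-1/20}$, Taylor's formula in $w$ allows us to replace $\Gamma_s$ by $\frac{2\pi}l\boldsymbol\delta(w)$, with a negligible change of the density.

The operators $e\cdot\nabla_x$ and $e\cdot\nabla_v$ commute with functions of $(y,u)$. Hence $K_t^{I_j}(V\Theta_{I_j})$ may be replaced by
\[
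\pi\,e\cdot(m_j'\nabla_x-m_j\nabla_v)\bigl[V\boldsymbol\delta(w)\bigr].
\]
Take $V=-m_2U\Xi/\pi$ for $j=1$ and $V=m_1U\Xi/\pi$ for $j=2$. In the sum the velocity derivatives cancel, and we are left with $\Delta\Xi\,(e\cdot\nabla_xU)\boldsymbol\delta(w)$. We conclude by \eqref{Xi} and \eqref{linedensity}.
\end{proof}

\subsection{The iteration}

At the beginning of stage $n$ we have a datum
\[
f_0^n=\mu+B+\sum_{n_0\le m<n}G_m,
\]
where $G_m$ is a sum of at most $2^{m+1}$ correctors of stage $m$. By \eqref{gbound} and Lemma~\ref{gap},
\begin{equation}\label{datum}
R_0f_0^n=1\ \text{ on }[0,1],\qquad
|\partial_{x,v}^\alpha(v\cdot\nabla_x)^jf_0^n|\le C_{\alpha,j}\lambda^{|\alpha|+j}\jp v^{-3}.
\end{equation}
The \emph{residual} of an admissible potential is
\[
r=R_\phi f_0^n-\Nc(\phi),\qquad0\le t\le1.
\]
It vanishes for $t\le\delta$, and it has zero mean by conservation of mass. Differentiating \eqref{density} and using \eqref{datum} gives $\|r\|_{C^m}\le C_m\lambda^m$. So $r$ satisfies the hypotheses of Proposition~\ref{lines}.

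These constants do not deteriorate from stage to stage. The constants in \eqref{gbound} use only the $L^2$ bound of Proposition~\ref{lines}, which does not involve the higher norms of $r$.

\begin{lemma}[Iteration]\label{iteration}
For every $N\ge N_*$ there is $n_*(N)$ such that the following holds for $n\ge\max(n_0,n_*(N))$. Let $\phi_1,\dots,\phi_p$, with $p\le P$, be admissible potentials, not necessarily distinct, whose residuals are bounded by $\lambda_n^{-N}$. Let $\Phi^i$ be the sum of the pulses of the $i$-th group of stage $n$. Let $G_n$ be the sum over $i$ and $e$ of the correctors built from $\phi_i$, its residual, and the $i$-th group. Then, for each $i$,
\[
\bigl|R_{\phi_i+b\Phi^i}(f_0^n+G_n)-\Nc(\phi_i+b\Phi^i)\bigr|\le\lambda_{n+1}^{-N-1}\qquad\text{on }[0,1]\times\T^2.
\]
\end{lemma}

\begin{proof}
Fix $i$, and write $\phi=\phi_i$, $\Phi=\Phi^i$, and $f_0'=f_0^n+G_n$. Let $K_t$ be the sum of $K_t^I$ over the $i$-th group. Let $f$ be the solution of the linear Vlasov equation with potential $b\Phi$ and datum $f_0'$. Then $\tilde f(t)=f(t,x+tv,v)$ solves $\partial_t\tilde f=b\dot K_t\tilde f$. Write
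\[
\tilde f(t)=f_0'+bK_tf_0'+Q,\qquad\text{so that}\qquad(\partial_t-b\dot K_t)Q=b^2\dot K_tK_tf_0'.
\]
The characteristics change $v$ by at most one, so $|Q|\le Cb^2l^4\jp v^{-3}$.

The pulses in $\Phi$ end before $\phi$ starts. Therefore
\[
R_{\phi+b\Phi}f_0'(t)=R_\phi[\tilde f(t)](t),\qquad\Nc(\phi+b\Phi)=\Nc(\phi)+\kappa b\Phi+O(b^2).
\]
The new residual is thus
\begin{equation}\label{newresidual}
r+R_\phi G_n+bR_\phi[K_tf_0^n]+bR_\phi[K_tG_n]-\kappa b\Phi+O(b^2l^4).
\end{equation}
We show that the first five terms add up to a negligible function.

\textbf{Different directions.}
Suppose that a pulse with direction $e$ acts on a corrector of stage $n$ with direction $e'$. The result is a superposition of slow functions times exponentials with
\[
\eta-tk=\pm l(s-t)e\pm l(s'-t)e',\qquad|s-s'|\ge2h,\quad s,s'\le t_*/2.
\]
This vector has length at least $cl(|s-t|+|s'-t|)$. By Lemma~\ref{mixing} the density is negligible for all $t\in[0,1]$.

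\textbf{Times $t\le t_*$.}
Here $r=0$, $R_\phi=R_0$, and $R_0G_n=0$. By Proposition~\ref{principal}, $R_0[K_t(\mu+B)]-\kappa\Phi$ is negligible.

Let $I$ have direction $e$. Let $g$ be a corrector of an earlier stage, or a corrector of stage $n$ with direction $e$. By Lemma~\ref{gap}, $|e^\perp\cdot(\eta-tk)|\ge\delta/16$ on its spectrum. For a stage $m<n$ we use here that $t_*\le\delta_{m+1}$. The operator $K_t^I$ changes $e^\perp\cdot(\eta-tk)$ by at most $CPt_*<\delta/16$. Hence $R_0[K_t^Ig](t)=0$ by \eqref{invisible}.

\textbf{Times $t\ge t_*$.}
Here $\Phi=0$. By \eqref{datum}, $f_0^n$ is slow. Thus $G_n$ and $K_tf_0^n$ are superpositions of slow functions times $e^{\pm ile\cdot(x+sv)}$ with $s\le t/2$. Their densities are negligible by Lemma~\ref{mixing}.

The correctors of the other groups use other windows. Their contribution to $R_\phi[K_tG_n]$ is negligible by the first paragraph of the proof of Lemma~\ref{echo}. By that lemma, the correctors of the $i$-th group contribute $\sum_eF_e\tilde c_e$ to \eqref{newresidual}, up to a negligible error. This cancels $r$ by \eqref{cancel}.

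Altogether, \eqref{newresidual} is bounded by $C\lambda^{5-4N/3}+C_{2N}\lambda^{-2N}$. Since $l\le\lambda^{5/4}$ and $N\ge100$, this is at most $l^{-N-1}$ for $n$ large in terms of $N$.
\end{proof}

\section{Convergence and nontriviality}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a nondecreasing sequence of integers $N_n\to\infty$ such that
\[
N_n\ge N_*,\qquad N_{n+1}\le N_n+1,\qquad n\ge n_*(N_n)
\]
for all large $n$. It does not depend on $n_0$ or on $\mu\in\mathcal M$.

\textbf{Passage to the limit.}
At stage $n_0$ we start from the datum $\mu+B$ and the potential $\phi=0$, whose residual is zero. At stage $n$ we list every current potential twice and apply Lemma~\ref{iteration} with $N=N_n$. The list has $2^{n-n_0+1}\le P$ entries. The two copies of a potential receive different groups of pulses, so we obtain a binary tree of potentials.

Since $N_n\to\infty$, \eqref{gbound} shows that
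\[
f_0=\mu+B+\sum_{n\ge n_0}G_n
\]
converges in $\Sc$. Each seminorm of $f_0-\mu$ tends to zero as $n_0\to\infty$, uniformly in $\mu\in\mathcal M$. The term added to a potential at stage $n$ has $C^m$ norm at most $C_m\lambda_n^{-2N_n/3}\lambda_{n+1}^m$. Hence, along each infinite branch, the potentials converge in $C^\infty$ to some $\phi$.

The residuals tend to zero, and dominated convergence gives
\[
R_\phi f_0=\Nc(\phi)\qquad\text{on }[0,1]\times\T^2.
\]
The linear Vlasov equation with a smooth potential and a datum in $\Sc$ has its solution in $C^\infty([0,1];\Sc)$. So each branch gives a solution of \eqref{vlasov} in this class. By \eqref{datum} we also have $R_0f_0=1=\Nc(0)$, so the free flow is a solution as well.

\textbf{Positivity.}
Let $\Omega(s)$ be the supremum of $|f_0-\mu|(x,v)$ over $x\in\T^2$, $|v|\ge s$, and $\mu\in\mathcal M$. For every $M$, $\sup_s\jp s^M\Omega(s)\to0$ as $n_0\to\infty$. Let $c_0$ be the minimum of $\mu_0$ on $\frac12\le|v|\le1$. In \eqref{class} take
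\[
\epsilon_j=c_0^{-1}4^j\,\Omega(2^{j-1}).
\]
For large $n_0$ this defines an element $\mu\in\mathcal M$, and $\mu\to\bar\mu$ in $\Sc$ as $n_0\to\infty$. Moreover, $(\sum\epsilon_j)\mu_0\le\bar\mu/2$. Therefore
\[
\mu\ge\tfrac12\bar\mu+\Omega(2^{j-1})\qquad\text{for }2^{j-1}\le|v|\le2^j,\quad j\ge1,
\]
and $\mu\ge\bar\mu/2>\Omega(0)$ for $|v|\le1$. Hence $f_0>0$, and $f_0$ lies in any prescribed neighborhood of $\bar\mu$ once $n_0$ is large.

\textbf{Nontriviality.}
Suppose that the same $f$ solves \eqref{vlasov} with two potentials. Then $\nabla(\phi-\tilde\phi)\cdot\nabla_vf=0$. Multiplying by $v$ and integrating, we get $\nabla\phi=\nabla\tilde\phi$, since the density is positive. Different branches contain different pulses, and none of their potentials is constant in $x$. All these solutions are therefore distinct from one another and from the free flow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}\,{\rm(i)}]
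For unit vectors $e$, integration by parts gives $D_\mu(e,z)=\kappa+z^{-2}+O(|z|^{-3})$, locally uniformly in $\mu$. So the zeros stay in a bounded set, and stability is an open condition on $(\mu,e)$. Instability is also open, by Rouch\'e's theorem.

The stable directions of $\mu$ form a nonempty proper open subset of the circle of directions. Its boundary points are neither stable nor unstable, so they are marginal. If there are two of them, Theorem~\ref{main} applies.

Otherwise take one marginal direction $e$, and move its zero to $z=0$ by a Galilean transformation. Lemma~\ref{adjust} with $z_e=s$ gives equilibria arbitrarily close to $\mu$ for which $e$ is unstable and some direction is still stable. A circle with at most one point removed is connected, so these equilibria have at least two marginal directions. Theorem~\ref{main} applies to them.
\end{proof}

\section{Appendix}

We prove Theorem~\ref{dichotomy}\,(ii) by the argument of \cite{HKR}.

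\begin{proof}[Proof of Theorem~\ref{dichotomy}\,{\rm(ii)}]
Let $(f_1,\phi_1)$ and $(f_2,\phi_2)$ be smooth solutions with datum $f_0$. For the isothermal law, normalize the potentials to have zero mean. Then $\varphi=\phi_1-\phi_2$ has zero mean for both laws.

Integrate the equation for $f_1-f_2$ along the characteristics $X(s;t,x,v)$ of $\phi_1$. For small $t$ we can use $(x-X)/(t-s)$ as the new velocity variable. This gives
\[
\Nc(\phi_1)-\Nc(\phi_2)=\mathcal K_G\varphi:=\int_0^t\!\!\int\nabla\varphi\bigl(s,x-(t-s)v\bigr)\cdot G(t,s,x,v)\,dv\,ds,
\]
where $G(t,s)\to\nabla_vf_0$ in $\Sc$ as $t\to0$, uniformly in $s\le t$. In Fourier variables in $x$, the kernel of $\mathcal K_G$ is bounded by a seminorm of $G$ times
\[
|k'|\,\jp{k-k'}^{-3}\jp{(t-s)k'}^{-2}.
\]
By Schur's test, this seminorm controls the norm of $\mathcal K_G$ on $L^2((0,T)\times\T^2)$.

Given $\epsilon>0$, take $f_0$ close enough to $\mu$, and then $T$ small. The potentials are then small in $L^\infty$, and $G-\nabla\mu$ is small in this seminorm. It follows that
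\[
\|\varphi-\mathcal K_{\nabla\mu}\varphi\|_{L^2}\le\epsilon\|\varphi\|_{L^2}.
\]
On the mode $k\ne0$, the operator $\mathrm{Id}-\mathcal K_{\nabla\mu}$ is a causal convolution with Laplace transform $D_\mu(k,z)$. By stability and homogeneity, $|D_\mu|\ge c>0$. The Paley--Wiener theorem shows that the left-hand side is at least $c\|\varphi\|_{L^2}$. For $\epsilon<c$ we get $\varphi=0$, and hence $f_1=f_2$ on $[0,T]$.
\end{proof}

\end{document}
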